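\documentclass[12pt]{article}
\usepackage{amsthm, amsfonts, amsmath, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\id}{\mathrm{id}}

\title{Closed Forms of Constant Rank\\ and Their Surface Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We prove that Thurston's existence theorem for foliations on closed manifolds holds for transversely symplectic foliations, and for volume-preserving foliations of codimension at least two, whenever the leaves have dimension at least three. For two-dimensional leaves it is false. As a consequence, the surface action is the only obstruction to filling Thurston's holes symplectically, and we obtain cohomological criteria for the existence of closed forms of constant rank.
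\end{abstract}

\section{Introduction}

We study the equations
\begin{equation}\label{presymp}
d\omega=0,\qquad \omega^m\neq 0 \mbox{ at every point},\qquad \omega^{m+1}=0
\end{equation}
for a smooth $2$-form on a closed manifold $M$ of dimension $2m+k$, where $m\ge1$. The kernel of a solution is tangent to a {\em transversely symplectic foliation} with $k$-dimensional leaves. Such a form is carried by every regular common level of $k$ commuting integrals of a Hamiltonian system and, more generally, by every coisotropic submanifold of codimension $k$. Conversely, every solution comes from a coisotropic embedding \cite{Go}. Along with (\ref{presymp}) we treat the equations
\begin{equation}\label{decomp}
d\Omega=0,\qquad \Omega \mbox{ is non-zero and decomposable at every point}
\end{equation}
for a $q$-form on a manifold of dimension $q+k$. They describe {\em volume-preserving foliations} of codimension $q$. The problem is to decide which closed manifolds carry solutions, and with which cohomology class and kernel.

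Recall that a foliation determines a Haefliger structure, which is a foliation with singularities allowed, and an epimorphism from $TM$ to the normal bundle of this structure. We call any such pair a {\em formal foliation}. Haefliger \cite{Ha1,Ha2} proved that on an open manifold every formal foliation can be deformed to a true one, whatever the transverse geometry. Thurston \cite{Th1,Th2} did the same for closed manifolds when no transverse geometry is imposed; other proofs are given in \cite{EM2,Me}. Thurston fills certain holes with leaves that spiral as in a Reeb component, and this destroys a transverse volume. As far as we know, it has remained open whether his theorem holds for (\ref{presymp}) and (\ref{decomp}).

The picture is classical at the ends of the range of dimensions. For $k=1$ the equations are flexible: any cohomology class and any homotopy class of forms of maximal rank can be realised. This is due to Gromov for (\ref{decomp}), see \cite{Gr,As2}, and to McDuff \cite{McD} for (\ref{presymp}). The other ends are rigid. For $q=1$, a solution of (\ref{decomp}) forces $M$ to fibre over the circle \cite{Ti}. For $k=0$, equations (\ref{presymp}) define a symplectic form, and there are gauge-theoretic obstructions \cite{Ta}. We know of no general existence theorem on closed manifolds in the intermediate range $k\ge2$, $q\ge2$.

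One obstruction involves a quantity used in the theory of adiabatic invariants. If $\omega=d\alpha$ solves (\ref{presymp}), then the form $\alpha\wedge\omega^m$ is closed. Khodaeian, Kourliouros and Turaev \cite{KKT} use its integrals
\begin{equation}\label{action}
I(\Gamma)=\int_\Gamma\alpha\wedge\omega^m
\end{equation}
over $(2m+1)$-dimensional cycles, the {\em surface actions}, as action variables for partially integrable systems. Their argument rests on the fact that $I(\Gamma)$ {\em depends only on the cobordism class of $\Gamma$}. For the existence problem this fact is an obstruction: a hole cannot be filled if it contains a chain whose boundary has non-zero action. So Thurston's method cannot be followed. Instead, we modify the form only along submanifolds that bound.

Our main result is that {\em for $k\ge3$ and $q\ge2$, every formal transversely symplectic or volume-preserving foliation on a closed manifold is homotopic to a true one}, see Theorem \ref{main}. The restriction is sharp in the intermediate range: {\em for $k=2$ the statement fails in every codimension}, see Theorem \ref{two}. The obstruction there is a theorem of Connes on the average Euler characteristic of the leaves.

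There are two explicit consequences. First, let $M$ have $2m$ independent vector fields and dimension at least $2m+3$. Then {\em a rational class $\mathbf a$ contains a closed $2$-form of constant rank $2m$ if and only if $\mathbf a^{m+1}=0$}, and for exact forms {\em the surface actions can be given by any rational cohomology class}, see Theorem \ref{criteria}. For example, $S^7$ carries closed $2$-forms of constant rank $2$ and of constant rank $4$. Second, {\em for $k\ge3$ a hole of Thurston's type can be filled if and only if its surface action vanishes}, see Theorem \ref{holes}. Like Thurston's theorem, ours leaves open the homotopy-theoretic question of which Haefliger structures exist in general. We also do not determine which formal foliations can be realised when $k=2$.

The proof starts, as in \cite{EM2}, from the wrinkling theorem of Eliashberg and Mishachev. We close each wrinkle up into a double fold, by a variant of a construction in \cite{EGM}. A double fold is described by a function with two Morse points. The main step is to {\em trade these points for critical manifolds of codimension two}. It is related in spirit to Asimov's round handles \cite{As1}, and it is where $k\ge3$ is essential. Transversally to such a critical manifold we see an equilibrium of a frozen Hamiltonian system with one degree of freedom, and a slow drift of the parameters removes the singularity. On a transverse slice, the drift can change the periods of $\omega$ and the surface action. We arrange that all the critical manifolds bound, and then it changes neither these numbers nor the homotopy class of the Haefliger structure. For Theorems \ref{criteria} and \ref{holes} we take from \cite{KKT} the actions and their cobordism invariance; the averaging theorem proved there is not needed.

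\section{Foliations with a transverse symplectic or volume form.}

Fix $q\ge2$. Let $\Omega_0$ be either the standard symplectic form on $\R^q$, with $q=2m$, or the standard volume form. For $q=2$ we regard it as symplectic. Everything is $C^\infty$, and corners are smoothed without mention.

A {\em Haefliger structure} $\gamma$ on $M$ is given by an open cover $\{U_i\}$, maps $f_i:U_i\to\R^q$, and a cocycle of germs $\gamma_{ij}$ of $\Omega_0$-preserving diffeomorphisms such that $f_i=\gamma_{ij}\circ f_j$. It can be pulled back by any smooth map. It has a closed form $\Omega_\gamma=f_i^*\Omega_0$, a normal bundle $\nu_\gamma$ of rank $q$, and a differential $d\gamma:TM\to\nu_\gamma$. We call $\gamma$ a {\em foliation} when $d\gamma$ is onto. In this case $\Omega_\gamma$ solves (\ref{presymp}) or (\ref{decomp}). By the Darboux theorem, every solution comes from a unique foliation.

\begin{definition}
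A formal foliation is a pair $(\gamma,\Phi)$, where $\gamma$ is a Haefliger structure and $\Phi:TM\to\nu_\gamma$ is an epimorphism. A foliation $\gamma$ is identified with $(\gamma,d\gamma)$. A homotopy between two formal foliations is a Haefliger structure $\tilde\gamma$ on $M\times[0,1]$, with an epimorphism $TM\times[0,1]\to\nu_{\tilde\gamma}$, which restricts to them at the two ends.
\end{definition}

A homotopy preserves the cohomology class of $\Omega_\gamma$. In the exact symplectic case it also preserves the surface actions. Indeed, the form $\tilde\omega=d\tilde\alpha$ of $\tilde\gamma$ is locally pulled back from $\R^{2m}$, so
\begin{equation}\label{stokes}
I(\Gamma\times\{1\})-I(\Gamma\times\{0\})=\pm\int_{\Gamma\times[0,1]}\tilde\omega^{m+1}=0 .
\end{equation}
The action does not depend on the choice of the primitive, because the product of a closed $1$-form with $\omega^m$ is exact.

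\begin{theorem}\label{main}
Let $\dim M=q+k$ with $q\ge2$ and $k\ge3$. Let $A\subset M$ be a closed set, possibly empty, with relatively compact complement. Then every formal foliation on $M$ which is a foliation near $A$ is homotopic, relative to a neighbourhood of $A$, to a foliation.
\end{theorem}

\begin{proof}
By \cite{Ha2}, $\gamma$ is induced by a map $f$ from $M$ to a manifold with a foliation $\mathcal G$ of the same transverse type. Triangulate $M$ so finely that $f$ sends each simplex into a chart of $\mathcal G$, and that our pair is a foliation near the simplices meeting $A$. Transversality to $\mathcal G$ is an open condition, invariant under diffeomorphisms of $M$. So the local $h$-principle of Gromov and Phillips \cite[Section 7.2]{EM3} gives a homotopy, $C^0$-small on $f$ and fixed near those simplices, after which we have a foliation near the codimension-one skeleton. In each of the finitely many remaining top-dimensional simplices, $\gamma$ is induced by a single map to $\R^q$ which is a submersion near the boundary.

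A {\em wrinkle} is a map which, in suitable coordinates in the source and the target, is the restriction of
\begin{equation}\label{wrinkle}
w(y,z,x)=\big(y,\ z^3+3(|y|^2-1)z+Q(x)\big)
\end{equation}
to some neighbourhood $U$ of the disc $\mathcal D=\{|y|^2+z^2\le1,\ x=0\}$. Here $(y,z,x)\in\R^{q-1}\times\R\times\R^k$, and $Q=\sum\pm x_i^2$ has some index $\lambda\in[0,k]$. The {\em regularised differential} is obtained by adding $\eta\,dz$ to the differential of the last component. The function $\eta\ge0$ is supported near $\mathcal D$ and makes the coefficient of $dz$ positive on $\{x=0\}$. Such functions form a convex set.

The wrinkling theorem \cite[Theorem 1.5A]{EM1} says the following. A map covered by an epimorphism of tangent bundles, equal to its differential near a closed set, is homotopic relative to this set to a map which is a submersion outside disjoint wrinkles. Moreover, the epimorphism is homotopic, relative to the same set, to the regularised differential. It therefore suffices to remove one wrinkle by a homotopy supported in $U$. Note that $U$ may be arbitrarily thin, so the wrinkle cannot simply be cancelled.

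Put
$$g_0(z,x)=z^3-3z+Q(x).$$
This function has a critical point of index $\lambda$ on the level $-2$ and one of index $\lambda+1$ on the level $2$. By a {\em model ball} we mean a neighbourhood $B$ of the segment $[-1,1]\times\{0\}$ in $\R^{k+1}$ which is diffeomorphic to a closed ball. Let $S=S^1\times S^{q-2}$ if $q\ge3$, and $S=S^1$ if $q=2$.

\begin{lemma}\label{fold}
After a homotopy supported in $U$, the formal foliation is a foliation on $U$ outside an embedded copy of $S\times B$, where $B$ is a model ball. On $S\times B$, the Haefliger structure is induced by
$$\id\times g_0:S\times B\to S\times\mathcal I$$
from a symplectic or volume form $\Omega_S$ on $S\times\mathcal I$, where $\mathcal I$ is an open interval. The epimorphism is $\id\oplus(dg_0+\eta\,dz)$, with $\eta=\eta(z,x)$ supported in the interior of $B$.
\end{lemma}

We call a closed connected submanifold $F$ of codimension two a {\em planar critical manifold} of a function $g$ if it has a neighbourhood $F\times D^2$ on which $g=G(u,v)$, where $(u,v)\in D^2$ and the origin is the only critical point of $G$. A family of planar critical manifolds {\em bounds} if there are pairwise disjoint compact two-sided hypersurfaces $V$, one for each $F$, such that $\partial V=F$ and $V=F\times\{u\ge0,\ v=0\}$ near $F$.

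\begin{lemma}\label{planar}
Let $k\ge3$. For every model ball $B$ there is a function $g:B\to g_0(B)$, equal to $g_0$ near $\partial B$, whose critical set is a finite family of planar critical manifolds that bounds in the interior of $B$.
\end{lemma}

We first deduce the theorem from these lemmas. Let $g:B\to\mathcal I$ be any function, equal to $g_0$ near $\partial B$, with a critical set as in Lemma \ref{planar}.

\medskip
{\em The slow drift.} Let $\sigma$ be the closed $2$-form on $B$ which equals $\varepsilon\rho(u,v)\,du\wedge dv$ near each $F$ and vanishes elsewhere. Here $\rho\ge0$ has small support, $\rho(0)>0$, and the constant $\varepsilon\neq0$ may depend on $F$. In the symplectic and the volume case respectively, put
\begin{equation}\label{newform}
\Omega=(\id\times g)^*\Omega_S+\sigma,\qquad\quad
\Omega=(\id\times g)^*\Omega_S+\sigma\wedge\beta,
\end{equation}
where $\beta$ is the pull-back to $S$ of a volume form of $S^{q-2}$. The form $\Omega$ is closed. Outside the support of $\sigma$ it is the pull-back of $\Omega_S$ by a submersion.

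Near $S\times F$, the form $\Omega$ is pulled back from $S\times D^2$, which has dimension $q+1$. Write the volume form $\Omega_S^m$, respectively $\Omega_S$, as $dt\wedge\mu_t$ with $t\in\mathcal I$. Let $\beta_t$ be the restriction of $m\,\Omega_S^{m-1}$ to $S\times\{t\}$, respectively $\beta_t=\beta$. In both cases $\beta_t$ is a nowhere vanishing $(q-2)$-form on $S$, so $\beta_t=\iota_{R_t}\mu_t$ for a nowhere vanishing vector field $R_t$. On $S\times D^2$ the $q$-form $\Omega^m$, respectively $\Omega$, equals
$$dG\wedge\mu_G+\varepsilon\rho\,du\wedge dv\wedge\beta_G .$$
This is the contraction of the volume form $du\wedge dv\wedge\mu_G$ with the vector field
\begin{equation}\label{slowfast}
\dot u=\partial_vG,\qquad \dot v=-\partial_uG,\qquad \dot s=\varepsilon\rho(u,v)\,R_{G(u,v)}(s),
\end{equation}
where $s\in S$. The frozen system ($\varepsilon=0$) has equilibria at $u=v=0$, and for $\varepsilon\neq0$ there are none. So $\Omega$ has maximal rank on $S\times D^2$, and (\ref{newform}) defines a foliation $\gamma_1$ on $S\times B$ which agrees with the given one near the boundary.

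\medskip
{\em The Haefliger structure has not changed.} Each $V$ has a compact neighbourhood $\mathcal V=V^+\times[-r,r]$, where $V^+=V\cup(F\times[-r,0])$, and these neighbourhoods are disjoint. Extend $v$ to $\mathcal V$ as the second coordinate. Extend $u$ as a function on $V^+$ which is greater than $r$ outside $F\times[-r,r]$. We take $\rho$ to be supported in the disc of radius $r/3$.

Let $\widehat G:\R^2\to\mathcal I$ equal $G$ on the disc of radius $r/2$ and be constant outside the disc of radius $2r/3$. Define a Haefliger structure $\widehat\gamma$ on $S\times\R^2$ as the foliation (\ref{slowfast}) over the disc of radius $r/2$, and as the structure induced by $\id\times\widehat G$ outside the disc of radius $r/3$. On the overlap both are the same foliation.

We deform $\gamma_1$ in three stages, all fixed near $S\times\partial B$. First, deform $g$ linearly to a function equal to $\widehat G(u,v)$ on each $\mathcal V$. Nothing changes near the support of $\sigma$, and afterwards the structure on $S\times\mathcal V$ is induced from $\widehat\gamma$ by $\id\times(u,v)$. Second, replace $(u,v)$ by $(u-\kappa,v)$ and increase $\kappa$ from $0$. The image of $\partial\mathcal V$ stays where $\widehat G$ is constant, and for large $\kappa$ so does the image of all of $\mathcal V$. Now the structure is induced by $\id\times h$ for a single function $h:B\to\mathcal I$. Third, deform $h$ linearly to $g_0$. This joins $\gamma_1$ to the Haefliger structure of Lemma \ref{fold}.

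\medskip
{\em The epimorphism.} Every moment of this deformation comes with a function $h:B\to\mathcal I$; at the second stage it is $\widehat G(u-\kappa,v)$ on $\mathcal V$. Choose a complement $\xi_t\subset TS$ to $R_t$, smooth in $t$. Then
$$T(S\times B)=\xi_h\oplus(\R\oplus TB),$$
where the summand $\R$ is spanned by $R_h$. Denote the coordinate on this summand by $d\theta$.

The normal bundle splits as $\xi_h\oplus L$, where $L$ is an oriented plane bundle pulled back from $B\times[0,1]$. Indeed, where the structure is induced by $\id\times h$, the bundle $L$ is spanned by $R_h$ and $\partial_t$. Where it is induced from (\ref{slowfast}), $L$ is the pull-back of the quotient of $\R\oplus T\R^2$ by the vector $(\varepsilon\rho,\partial_vG,-\partial_uG)$. The two descriptions are glued by $\id\oplus dG$.

On the sphere $\partial(B\times[0,1])$ the prescribed epimorphisms have the form $\id\oplus\phi$, where $\phi:\R\oplus TB\to L$ does not depend on $s$. It suffices to extend $\phi$ over $B\times[0,1]$. The obstruction lies in $\pi_{k+1}(\mathrm{St})$, where $\mathrm{St}$ is the simply connected manifold of orthonormal pairs $(e_1,e_2)$ of covectors in $\R^{k+2}$. The map $(e_1,e_2)\mapsto e_1\wedge e_2$ is a circle bundle over its image, so it induces an isomorphism on $\pi_{k+1}$. Hence the obstruction is the difference class $o(g,\sigma)$ of the two fields
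\begin{equation}\label{diffclass}
dg\wedge d\theta+\sigma\qquad\mbox{and}\qquad(dg_0+\eta\,dz)\wedge d\theta
\end{equation}
of non-zero decomposable $2$-forms on $B$, which agree near $\partial B$.

Let $\mathsf r$ be the reflection $d\theta\mapsto-d\theta$. The involution $(e_1,e_2)\mapsto(\mathsf re_1,-\mathsf re_2)$ changes $\sigma$ to $-\sigma$ in (\ref{diffclass}) and fixes the other terms. Under the bundle projection $\mathrm{St}\to S^{k+1}$, $(e_1,e_2)\mapsto e_1$, it covers a map of degree $-1$. So $o(g,\sigma)+o(g,-\sigma)$ comes from the fibre $S^k$. Since $\pi_{k+1}(S^k)=\mathbb Z/2$ for $k\ge3$, we get
\begin{equation}\label{four}
2\,o(g,\sigma)+2\,o(g,-\sigma)=0 .
\end{equation}

We now make a particular choice of $g$ and $\sigma$. Near three regular points of $g_0$ outside the support of $\eta$, create cancelling pairs of critical points of indices $\lambda$ and $\lambda+1$, as described at the end of the proof of Lemma \ref{fold}. The homotopy class of the regularised differential does not change. The new function contains four disjoint, equally oriented copies of $(B_0,g_0)$, for a small model ball $B_0$, up to increasing affine changes of the values.

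Apply Lemma \ref{planar} to $B_0$, and insert the resulting function into all four copies. Use the correspondingly rescaled form $\sigma$ in two of them and $-\sigma$ in the other two. Difference classes add, so the total obstruction is zero by (\ref{four}). This removes the wrinkle, and it remains to prove the lemmas.

\bigskip
\textit{Proof of Lemma \ref{fold}.}
Write $D_\varrho=\{|y|\le\varrho,\ z=0,\ x=0\}$. The half-space
$$\{z=0,\ x_1\ge0,\ x_2=\dots=x_k=0\}$$
has dimension $q$. Embed $S$ in it as a hypersurface which lies in $U$ and meets $\{x_1=0\}$ exactly in $D_\varrho$, for some $\varrho>1$. For instance, take the boundary of a thin lens with a flat bottom and, if $q\ge3$, with a small $1$-handle attached to its top. On $S$ we have $w=(y,\pm x_1^2)$, which is an embedding.

Let $n$ be a vector field transverse to $w(S)$ and equal to the last coordinate vector along $w(D_\varrho)$. Put $j(s,t)=w(s)+t\,n(s)$. Near $S\cup\mathcal D$ we can write $w=j\circ(\pi,g)$. Here $\pi$ is a submersion onto $S$ which is the identity on $S$, the function $g$ vanishes on $S$, and $(\pi,g)$ is given by (\ref{wrinkle}) near $\mathcal D$. The map $j$ is a local diffeomorphism near the image of $S\cup\mathcal D$, and we use it to pull the symplectic or volume form back from the target.

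We next extend the normal form along $S$. The differential $dg$ is a section of the oriented conormal plane bundle of $S$ in $\{x_2=\dots=x_k=0\}$. It has no zeros outside $D_1$, since $w$ is a submersion there. So there is a function $x_1'$, vanishing on $S$ and equal to $x_1$ near $D_1$, such that $dg,dx_1'$ is a basis of this bundle outside $D_1$. Put $x'=(x_1',x_2,\dots,x_k)$. Choose a function $\tau$ on $S$, equal to $|y|^2-1$ near $D_1$ and positive outside $D_1$. Where $\tau\circ\pi>0$, define $z'$ by
$$(z')^3+3(\tau\circ\pi)\,z'=g-Q(x').$$
Near $D_1$ this gives $z'=z$. Dropping the primes, we have coordinates $(s,z,x)$ near $S\cup\mathcal D$ in which
\begin{equation}\label{normal}
\pi=s,\qquad g=z^3+3\tau(s)z+Q(x).
\end{equation}
Their domain contains a box $S\times\{|z|,|x|\le r\}$.

Keeping $r$ fixed, we may assume that $\tau\le\delta$, with $\delta>0$ as small as we like. To see this, take $\tau'$ equal to $\tau$ where $\tau\le\delta/2$, and with $0<\tau'\le\min(\tau,\delta)$ elsewhere. Where $\tau>0$, change $z$ by the rule $z^3+3\tau z=(z')^3+3\tau'z'$. Then $|z|\le|z'|$, so the new box lies in the old one.

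Let $\chi(z,x)$ be a cut-off function supported in the box and equal to $1$ on the box of half the size. Let $\psi:S\to[0,1]$ equal $1$ where $\tau\ge-\delta$ and $0$ where $\tau\le-2\delta$. Consider
$$g_\kappa=g-6\kappa\delta\,\psi(s)\chi(z,x)\,z,\qquad \kappa\in[0,1].$$
For $s$ in the support of $\psi$, this function of $(z,x)$ is $O(\delta)$-close to $z^3+Q(x)$ in $C^1$. So for small $\delta$ it has no critical points between the two boxes. In the smaller box it has the form (\ref{normal}), with $\tau$ replaced by $\tau-2\kappa\delta\psi$. One function $\eta$, supported where this normal form holds, regularises the differential for all $\kappa$. Thus we have a homotopy of formal foliations.

At $\kappa=1$ the coefficient $\tilde\tau=\tau-2\delta\psi$ is negative on all of $S$. Dividing $z$, $x$ and $t$ by $|\tilde\tau|^{1/2}$, $|\tilde\tau|^{3/4}$ and $|\tilde\tau|^{3/2}$ turns the map into $\id\times g_0$ on $S\times B$, for a small model ball $B$. By convexity, we may replace $\eta$ by a function independent of $s$ and supported in the interior of $B$. This proves the lemma.

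The same computation, with $S$ a point and $\tau>0$, creates a rescaled copy of $g_0$ near any regular point of a function, for any $\lambda$. The new regularised differential is homotopic to the old differential.

\bigskip
\textit{Proof of Lemma \ref{planar}.}
We use two operations on a function $g$ on a $(k+1)$-dimensional manifold. Neither enlarges its range. For the standard facts on handles, see \cite{Mi}.

\medskip
{\em Merging.} Suppose that two Morse points of indices $i$ and $k+1-i$, where $1\le i\le k$, lie on the same level $c$, and are joined in this level by an arc with no other critical points. We claim that they can be replaced, in any neighbourhood of the arc, by planar critical manifolds that bound in this neighbourhood.

Put $a=i-1$ and $b=k-i$, so that $a+b=k-1$. The two handles are attached to the level $c-\delta$ along disjoint framed spheres $S^a$ and $S^b$, which are joined by an arc. A thin neighbourhood $K$ of the spheres and this arc is the boundary connected sum of $S^a\times D^{b+1}$ and $D^{a+1}\times S^b$. Let $W$ be the part of $\{|g-c|\le\delta\}$ that lies over $K$ with respect to a gradient-like field. Thus $W$ is $K\times[0,1]$ with the two handles attached. It is a boundary connected sum of two balls, hence a ball, and it can be taken arbitrarily close to the given arc.

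Consider the $(k-1)$-dimensional manifold
$$P=(S^a\times D^b)\cup(D^a\times S^b)\subset S^a\times S^b .$$
In $P\times[-2,2]$ take the spheres $S^a\times\{0\}\times\{1\}$ and $\{0\}\times S^b\times\{-1\}$, with their product framings. Shrinking along the last coordinate identifies $P\times[-2,2]$ with
$$\big(S^a\times D^b\times[\tfrac12,2]\big)\cup\big(D^a\times D^b\times[-2,2]\big)\cup\big(D^a\times S^b\times[-2,-\tfrac12]\big),$$
which is $K$. The framed spheres correspond to the attaching spheres, up to orthogonal changes of coordinates in the handles.

Thicken $P\times\{0\}$ on one side, and let $F'$ be the boundary of the thickening, pushed slightly into the interior of $K$. It is a closed hypersurface which contains a copy of $P$. After compressing the heights of the two spheres, we may suppose that both handles are attached inside a collar $C=F'\times[-2,2]\subset K$. The attaching spheres lie at the heights $\pm1$, with the framings induced from $F'$, and their projections to $F'$ meet transversally at exactly one point.

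Let $Z$ be $C\times[0,1]$ with the two handles attached to $C\times\{1\}$. Pulling the handles out on a stalk, we get
\begin{equation}\label{stalk}
W\cong\big(K\times[0,1]\big)\ \cup\ \big(C\times[0,1]\big)\ \cup\ Z .
\end{equation}
The middle piece is glued by one end to $C\subset K\times\{1\}$ and by the other to $C\times\{0\}\subset Z$. The diffeomorphism is the identity near the bottom and the side of $W$.

Now $Z$ is $F'\times D^2$ with handles attached over two different points of $\partial D^2$. Identify $D^2$ with $[-1,1]^2$ so that these points become $(\pm1,0)$, and so that $C\times\{0\}$ lies over the side $(-1,1)\times\{-1\}$. Then $Z=X\times[-1,1]$, where $X$ is $F'\times[-1,1]$ with a $k$-dimensional handle attached along $S^b$ at one end, and another along $S^a$ at the other end. Read from the first end, the cobordism $X$ has two handles, of indices $a$ and $a+1$. In its middle level $F'$, the belt sphere of the first is $S^b$ and the attaching sphere of the second is $S^a$. They meet transversally once, so the handles cancel. Hence $X\cong F\times[0,1]$ for a closed manifold $F$, and
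$$Z\cong F\times D^2 .$$

So (\ref{stalk}) builds $W$ from $K\times[0,1]$ by adding $F\times D^2$, and then the product of $F'$ with a two-dimensional $1$-handle. The corresponding function on $W$ has a minimum $u^2+v^2$ along $F$, a saddle $v^2-u^2$ along $F'$, and no other critical points. By the uniqueness of collars, it can be made equal to $g$ near $\partial W$.

To see that the components of $F$ and $F'$ bound, join them to $\partial W$ by cylinders. For $F'$, go down the stalk and then down to $K\times\{0\}$. For $F$, go along a radius of $D^2$ to the side $\partial X\times[-1,1]$, which does not meet the stalk. The cylinders are disjoint, and each starts along a fixed ray of the $(u,v)$-plane. They end on disjoint closed connected hypersurfaces of the sphere $\partial W$. Each of these bounds a domain that avoids a fixed base point, and any two such domains are nested or disjoint. Prolong the cylinders into a thin outer collar of $\partial W$, and cap them with these domains at distinct heights, placing a smaller domain below any domain containing it. This gives the hypersurfaces $V$ and proves the claim.

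\medskip
{\em Birth.} A {\em tube} is an embedded $D^k\times[c_-,c_+]$ on which $g$ is the last coordinate. Let $c_-<c<c'<c_+$ and $1\le i\le k-1$. Create a cancelling pair of indices $i$ and $i+1$ in the tube, between the levels $c$ and $c'$. Then lower the first critical value to $c$ and raise the second to $c'$. Inside the tube, the level $c$ is a disc with a sphere $S^{i-1}$ collapsed to the critical point, and the level $c'$ is a disc with a sphere $S^{k-i-1}$ collapsed. Both spheres are non-empty. So each new critical point is joined to the side of the tube by an arc in its own level.

\medskip
We combine the two operations. Say that a Morse point outside a tube is {\em attached} to it if it is joined to the side of the tube by an arc in its level, with no other critical points. Suppose that $p$ and $p^*$ are attached to one tube at different interior levels, and let $(i,c)$ be the index and the level of $p$. Choose two disjoint thinner tubes in the given one. In the first, give birth to a pair in which one point has index $k+1-i$ and level $c$. Merge this point with $p$. The other point of the pair takes the place of $p$, and we obtain the moves
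\begin{align*}
\mathsf U:&\quad (i,c)\mapsto(k+2-i,\ c'),\quad\mbox{for any }c'>c,\quad\mbox{if }2\le i\le k;\\
\mathsf D:&\quad (i,c)\mapsto(k-i,\ c'),\quad\mbox{for any }c'<c,\quad\mbox{if }1\le i\le k-1 ,
\end{align*}
where $c'\in(c_-,c_+)$. The new point and $p^*$ are attached to the second tube, since the merging takes place near an arc in the level $c$ which avoids this tube. So the moves can be repeated, and the balls $W$ can be taken disjoint. When the moving point arrives at the level of $p^*$ with index $k+1-\mathrm{ind}\,p^*$, one more merging removes both.

Let $1\le\lambda\le k-1$. A gradient trajectory of $g_0$ through a generic point close to the origin passes near both critical points. Inside $B$, it runs from a level below $-2$ to a level above $2$. In Morse coordinates, its points on the levels $\pm2$ are joined to the critical points by rays. So both critical points are attached to a tube around this trajectory. We have to move from $(\lambda,-2)$ to $(k-\lambda,2)$. With $\delta$ small, this is done by
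\begin{align*}
&(\lambda,-2)\stackrel{\mathsf U}{\longmapsto}(k+2-\lambda,\,0)\stackrel{\mathsf U}{\longmapsto}(\lambda,\,2+\delta)\stackrel{\mathsf D}{\longmapsto}(k-\lambda,\,2) &&\mbox{if }\lambda\ge2,\\
&(1,-2)\stackrel{\mathsf D}{\longmapsto}(k-1,\,-2-\delta)\stackrel{\mathsf U}{\longmapsto}(3,\,0)\stackrel{\mathsf U}{\longmapsto}(k-1,\,2) &&\mbox{if }\lambda=1 .
\end{align*}
The second line is allowed because $k\ge3$.

Let $\lambda=0$. A small sublevel ball around the minimum is the union of $S^{k-1}\times D^2$ and a $k$-handle. So we can replace the minimum by a planar critical sphere and a Morse point of index $k$, on a level $c$ close to $-2$. A generic gradient trajectory close to the segment $[-1,1]\times\{0\}$ comes up from the critical sphere and passes near the point of index $1$. Both Morse points are attached to a tube around it, as the level $c$ in the small ball is a $k$-sphere with two points identified. The moves
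$$(k,c)\stackrel{\mathsf U}{\longmapsto}(2,0)\stackrel{\mathsf U}{\longmapsto}(k,2)$$
and a last merging remove them. The critical sphere bounds the prolonged core disc of the $k$-handle. The balls $W$ are disjoint from this sphere and from each other, so an isotopy fixed near the sphere pushes the disc off their neighbourhoods. Hence the whole family bounds.

Finally, the case $\lambda=k$ reduces to $\lambda=0$ by changing the signs of $g_0$ and $z$.
\end{proof}

For $k=2$ and $\lambda=1$ no such sequence of moves exists. The next result shows that no other argument can give the theorem for $k=2$. We use a theorem of Connes (\cite[Section I.5]{Co}, see also \cite{Ca}): if an oriented two-dimensional foliation of a closed manifold has positive average Euler characteristic with respect to an invariant transverse measure, then some leaf is a sphere. For a transverse volume form, the average Euler characteristic is the integral of its product with the Euler class of the leaves.

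\begin{theorem}\label{two}
For every $q\ge2$ (even in the symplectic case), the torus $T^{q+2}$ carries a formal foliation which is not homotopic to a foliation.
\end{theorem}

\begin{proof}
Let $\gamma$ be induced by the projection $T^2\times T^q\to T^q$. Take a map $n:T^2\to S^2\subset\R^3$ of non-zero degree. Using the standard trivialisations, define
$$\Phi:\R^3\oplus\R^{q-1}\to\R\oplus\R^{q-1},\qquad \Phi(\zeta,\zeta')=(\langle n,\zeta\rangle,\zeta').$$
The kernel of $\Phi$ is $n^*TS^2$. Choose the sign of the degree so that the Euler class of the kernel pairs positively with the transverse volume class. Both classes are preserved by homotopies. So a foliation homotopic to $(\gamma,\Phi)$ would have a spherical leaf. The Euler class takes the value $2$ on this leaf, which is impossible as $\pi_2(T^{q+2})=0$.
\end{proof}

To apply Theorem \ref{main}, one needs Haefliger structures. Let $\mathcal B$ be the classifying space of those whose normal bundle is trivialised. The class of $\Omega_\gamma$ defines a map $\mathcal B\to K(\R,\deg\Omega_0)$. Haefliger \cite{Ha2} showed that this map is $q$-connected; see also \cite{McD}. So on a manifold of dimension at most $q$, every real class of degree $\deg\Omega_0$ is the class of a Haefliger structure with trivial normal bundle.

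\begin{theorem}\label{criteria}
Let $M$ be a closed manifold of dimension at least $q+3$ with $q\ge2$ pointwise independent vector fields.
\begin{enumerate}
\item If $q=2m$, a class $\mathbf a\in H^2(M;\Q)$ contains a solution of (\ref{presymp}) if and only if $\mathbf a^{m+1}=0$.
\item If $q=2m$, then for every $\mathbf a\in H^{2m+1}(M;\Q)$ there is an exact solution of (\ref{presymp}) whose surface actions are $I(\Gamma)=\langle\mathbf a,[\Gamma]\rangle$.
\item A class $\mathbf a\in H^q(M;\Q)$ contains a solution of (\ref{decomp}) if and only if $\mathbf a^2=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
The conditions are clearly necessary. In the three cases, let $\Sigma$ be $\mathbb{CP}^m$, $S^{2m+1}$ and $S^q$, and let $\mathbf h$ be the generator of its cohomology ring. The rationalisation of $\Sigma$ is an Eilenberg--MacLane space if $\Sigma$ is an odd sphere. Otherwise it is the homotopy fibre of the operation $\mathbf h^{m+1}$, respectively $\mathbf h^2$. So $\mathbf a$ is induced by a map from $M$ to this rationalisation. The latter is a telescope of self-maps of $\Sigma$ that multiply $\mathbf h$ by positive integers; for $\mathbb{CP}^m$, raise the homogeneous coordinates to a power. By compactness, there is a smooth map $f:M\to\Sigma$ with $f^*\mathbf h=l\,\mathbf a$ for some integer $l>0$.

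In the first and third cases, take a Haefliger structure on $\Sigma$ with trivial normal bundle and class $\mathbf h/l$. In the second case, start with the Hopf foliation of $S^{2m+1}$, defined by $d\alpha$ for the standard contact form $\alpha$. The surface action of the sphere is positive. Since $\pi_{2m}(SO(2m))$ is finite, the pull-back by a suitable self-map of positive degree has trivial normal bundle. After rescaling $\alpha$, the action is $1/l$.

Pull this structure back by $f$. The vector fields provide an epimorphism onto its trivial normal bundle, so Theorem \ref{main} deforms it to a foliation. The cohomology class is preserved, and so are the surface actions by (\ref{stokes}).
\end{proof}

Finally, we return to the holes. In Thurston's proof they have the form $\R^q\times D^2\times S^{k-2}$, with compactly supported holonomy along $\partial D^2$. Let $H$ be a compactly supported function on $\R^{2m}\times S^1$, and let $t$ be the angular coordinate on $D^2$. Then $\Omega_0-dH\wedge dt$ solves (\ref{presymp}) near $\R^{2m}\times\partial D^2$, and its holonomy is the period map of the Hamiltonian $H$. The surface action of this hole is, up to a factor, the Calabi invariant of $H$. For flat surface bundles, its role as an obstruction to filling was studied by Bowden \cite{Bo}.

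\begin{theorem}\label{holes}
Let $N$ be a closed manifold of positive dimension. The form $\Omega_0-dH\wedge dt$ extends from a neighbourhood of the boundary to a solution of (\ref{presymp}) on $\R^{2m}\times D^2\times N$, equal to $\Omega_0$ outside a compact set, if and only if
$$\int_{\R^{2m}\times S^1}H\,\Omega_0^m\wedge dt=0 .$$
\end{theorem}

\begin{proof}
Let $\Gamma$ be the boundary of the product of a large ball in $\R^{2m}$, the disc $D^2$ and a point of $N$. Compute (\ref{action}) with $\alpha=\alpha_0-H\,dt$, where $d\alpha_0=\Omega_0$. Integration by parts gives
$$I(\Gamma)=\pm(m+1)\int H\,\Omega_0^m\wedge dt .$$
If the form extends, then $I(\Gamma)=0$ because $\Gamma$ bounds.

For the converse, reparametrise time so that $H$ vanishes near $t=0$; this is a homotopy of Haefliger structures. Trivialise the normal bundle by $T\R^{2m}$. We get a structure on $\R^{2m}\times(0,1)$ which is standard outside a compact set, that is, an element of $\pi_{2m+1}(\mathcal B)$. Hamiltonian isotopies which are homotopic with fixed ends give the same element, and concatenation corresponds to addition. So this is a homomorphism to an abelian group from the universal cover of the group of compactly supported Hamiltonian diffeomorphisms of $\R^{2m}$. By Banyaga \cite{Ba}, the commutator subgroup of this cover is the kernel of the Calabi invariant. Hence our element is zero.

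The Haefliger structure therefore extends over $\R^{2m}\times D^2$, with trivialised normal bundle and standard outside a compact set. Near the boundary and near infinity, its differential is the identity on $T\R^{2m}$. Epimorphisms with this property form a convex set, so the differential extends as well. Multiply by $N$. The leaves now have dimension at least three, and the relative form of Theorem \ref{main} gives the required foliation.
\end{proof}

\end{document}
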